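\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\bi}{{\bar\imath}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Elliptic recursion for arbitrary Virasoro conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

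\begin{document}

\begin{abstract}
We extend Zamolodchikov's elliptic recursion in the internal weight to Virasoro conformal blocks of every genus, with any number of insertions, in every channel. The nome is replaced by the sewing parameters of flat coordinates for quadratic differentials on the pairs of pants. We prove that in these coordinates the block has a limit as the weights go to infinity along a line. The limit is an explicit determinant, independent of the central charge. Together with the poles, it determines the block.

For the comb channel on the sphere we evaluate all factors in theta functions. This proves an asymptotic formula that Artemev and Khromov obtained by the WKB method.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\part{Introduction}

Correlation functions in two-dimensional conformal field theory are assembled from Virasoro conformal blocks \cite{BPZ}. A block is a power series attached to a trivalent graph, called its channel. Its definition involves inverse Gram matrices of Verma modules, which makes it hard to compute. For the four-point block on the sphere, Zamolodchikov found two recursions that avoid these matrices, one in the central charge \cite{Z1} and one in the internal weight \cite{Z2}. The second, the \emph{elliptic recursion}, expands the block in the nome of an elliptic curve and is the standard way to evaluate it.

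A recursion in the weights requires the poles of the block and its behavior at large weights. The poles can be found in any channel, so the difficulty lies at large weights. This behavior was determined for the one-point block on the torus in \cite{P,FL,HJS}. Cho, Collier and Yin \cite{CCY} determined it for the necklace channel on the torus and, with two external weights also large, for the comb channel on the sphere. They extended the recursion in the central charge to all channels, but left open whether the nome expansion has an analogue for more points or higher genus \cite[Section 2.3]{CCY}. Artemev and Khromov \cite{AK} recently gave one for the comb channel. They use a WKB analysis at large central charge, and they note that the passage to finite central charge is not rigorous. The review \cite[Section 4.3.4]{R} reports no complete derivation even for four points.

In none of these recursions in the weights do three internal half-edges meet at a vertex. In particular, none of them applies in genus at least $2$. In this paper we prove an elliptic recursion for every channel.

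\section{Conformal blocks}
We first fix conventions and state the known results that we use.

\subsection{Verma modules}
Write the central charge as $c=1+6Q^2$ with $Q=b+b^{-1}$, so that
\[
[L_m,L_n]=(m-n)L_{m+n}+\tfrac{c}{12}(m^3-m)\delta_{m+n,0}.
\]
Let $M(h)$ be the Verma module with highest weight vector $|h\rangle$, and let $M(h)_N$ be its level $N$ subspace. The Shapovalov form is the symmetric form for which $|h\rangle$ has norm $1$ and $L_{-n}$ is adjoint to $L_n$. Its inverse $\Omega_N(h)\in M(h)_N\otimes M(h)_N$ satisfies
\begin{equation}\label{eq:adjoint}
(L_n\otimes1)\Omega_N=(1\otimes L_{-n})\Omega_{N-n}.
\end{equation}
Put $P_{k,l}=(kb+lb^{-1})/2$ and $h_{r,s}=Q^2/4-P_{r,s}^2$. By the Kac determinant formula \cite{FF}, the Gram determinant of $M(h)_N$ is a nonzero constant times
\begin{equation}\label{eq:kac}
\prod_{r,s\ge1,\ rs\le N}(h-h_{r,s})^{p(N-rs)},
\end{equation}
where $p$ is the partition function. If $b^2\notin\mathbb Q$, the numbers $h_{r,s}$ with $r,s\geq1$ are distinct, and $h_{r,s}+rs=h_{r,-s}$ is not among them.

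Let $U_-$ be the algebra generated by the $L_{-n}$, $n\geq 1$. There is an element $\chi_{r,s}=L_{-1}^{rs}+\cdots\in U_-$ of level $rs$ such that $\chi_{r,s}|h_{r,s}\rangle$ is a singular vector. It defines an embedding
\[
\iota:M(h_{r,s}+rs)\longrightarrow M(h_{r,s}).
\]
By a formula of Zamolodchikov, proved by Yanagida \cite{Y}, the norm of $\chi_{r,s}|h\rangle$ is
\begin{equation}\label{eq:norm}
A_{r,s}^{-1}(h-h_{r,s})+O\big((h-h_{r,s})^2\big),\qquad
A_{r,s}^{-1}=2\!\!\prod_{\substack{-r<k\le r,\ -s<l\le s\\ (k,l)\ne(0,0),(r,s)}}\!\!(kb+lb^{-1}).
\end{equation}

\subsection{Channels and frames}
A \emph{channel} is a finite connected trivalent graph with a nonempty set $\sE$ of edges and a set $\sL$ of legs. Loops and multiple edges are allowed. Each edge consists of two \emph{internal} half-edges $i,\bi$, and $\sI$ denotes the set of these. Legs also count as half-edges. A quantity indexed by an edge is indexed by either of its halves as well.

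To each vertex $v$ attach a Riemann sphere $S_v$, with a marked point $o_i$ for each half-edge $i$ at $v$. For each $i$, fix an ordering $i',i''$ of the other two half-edges at $v$. Let $z_i$ be the M\"obius coordinate taking the values $0,1,\infty$ at $o_i,o_{i'},o_{i''}$.

A \emph{frame} $w$ is a choice of holomorphic local coordinates $w_i=z_i+O(z_i^2)$ for $i\in\sI$. For legs we put $w_l=z_l$. The frame $w=z$ is the \emph{plumbing frame}. For small $q\in(\C^*)^\sE$, sewing the spheres by $w_iw_\bi=q_i$ gives a curve $C^w(q)$ with marked points $o_l$, $l\in\sL$.

\subsection{Three-point functionals}\label{sec:vertex}
Fix a frame and weights $h\in\C^{\sE\sqcup\sL}$. Let $\xi$ be a rational vector field on $S_v$ with poles only at the marked points, and expand it as $\xi=\sum_n\xi_{i,n}w_i^{n+1}\partial_{w_i}$ at $o_i$. It acts on $\bigotimes_{i\text{ at }v}M(h_i)$ by
\[
T(\xi)=\sum_{i,n}\xi_{i,n}L_n^{(i)}+c\,\kappa(\xi),\qquad
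\kappa(\xi)=\frac1{12}\sum_i\Res_{o_i}\ \xi\cdot\{w_i,z_i\}\,dz_i^2 ,
\]
where $\{\ ,\ \}$ is the Schwarzian derivative. There is a unique linear functional $\rho_v$ on this tensor product that equals $1$ on $\bigotimes|h_i\rangle$ and satisfies the \emph{Ward identities} $\rho_v\circ T(\xi)=0$.

We recall the reason. The $T(\xi)$ form a Lie algebra, by the residue theorem and the transformation law of the Virasoro cocycle. The sheaf of vector fields vanishing at three points is $\mathcal O(-1)$, which has no cohomology. Hence the vector fields $\xi$ have a basis $\xi^{i,n}$, $n\ge1$, characterized by expansions of the form
\[
\xi^{i,n}=\Big(\delta_{ij}w_j^{-n}+\sum_{m\ge0}C^{ij}_{nm}w_j^{m}\Big)w_j\partial_{w_j}\quad\text{at }o_j.
\]
By the PBW theorem, the tensor product is then free of rank one over the enveloping algebra of the $T(\xi)$. In this basis the Ward identities read
\begin{equation}\label{eq:ward}
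\rho_v(L_{-n}^{(i)}\psi)=-\sum_j\sum_{m\ge0}C^{ij}_{nm}\,\rho_v(L_m^{(j)}\psi)-c\,\kappa(\xi^{i,n})\rho_v(\psi).
\end{equation}
In particular, the values of $\rho_v$ on PBW monomials are polynomials in $c$ and $h$.

We need the Feigin--Fuchs formula for the projection of a singular vector \cite{FF,K}; see also \cite[(2.14)]{CCY}. In the plumbing frame, suppose $i,i',i''$ carry the weights $h_{r,s}$, $h'=Q^2/4-P'^2$ and $h''=Q^2/4-P''^2$. Then
\begin{equation}\label{eq:fusion}
\rho_v\big(\chi_{r,s}|h_{r,s}\rangle\otimes|h'\rangle\otimes|h''\rangle\big)
=f_{r,s}(h',h''):=\prod_{k,l}\big(P''^2-(P'+P_{k,l})^2\big),
\end{equation}
where $k=1-r,3-r,\dots,r-1$ and $l=1-s,3-s,\dots,s-1$.

\subsection{Blocks}
The conformal block in the frame $w$ is the formal power series
\begin{equation}\label{eq:block}
F^w(h;q)=\sum_{N\in\Z_{\ge0}^{\sE}}\ \prod_{e}q_e^{N_e}\cdot
\Big(\bigotimes_v\rho_v\Big)\Big(\bigotimes_{e\in\sE}\Omega_{N_e}(h_e)\otimes\bigotimes_{l\in\sL}|h_l\rangle\Big).
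\end{equation}
Its constant term is $1$, and its coefficients are rational functions of $c$ and $h$. The usual block, without its leading monomial, is the block $F^{\rm pl}$ in the plumbing frame.

\section{Results}

\subsection{Flat frames}
For $\beta\in\C^{\sE\sqcup\sL}$, let $\phi_v^\beta$ be the unique quadratic differential on $S_v$ that is holomorphic away from the marked points and equals $(\beta_i+O(z_i))(dz_i/z_i)^2$ at each $o_i$.

A \emph{direction} is a vector $u\in\C^{\sE\sqcup\sL}$ with $u_e\neq0$ for all $e\in\sE$. The simplest choice is $1$ on edges and $0$ on legs. In the coordinate $z=z_i$,
\[
\phi^u_v=\frac{\sigma_i(z,z)\,dz^2}{z^2(1-z)^2},\qquad
\sigma_i(y,z)=u_i+\tfrac12(u_{i'}-u_i-u_{i''})(y+z)+u_{i''}\,yz .
\]
The \emph{flat frame} of $u$ is defined by the condition $\phi_v^u=u_i(dw_i/w_i)^2$ for all $i\in\sI$. Explicitly,
\begin{equation}\label{eq:flat}
w_i=z_i\exp\int_0^{z_i}\Big(\frac{\sqrt{\sigma_i(z,z)/u_i}}{1-z}-1\Big)\frac{dz}{z}.
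\end{equation}
We write $F_u$ for the block in this frame, and call its sewing parameters $q_e$ the \emph{nomes}.

On $S_v\times S_v$ consider
\[
K_v(y,z)=\frac{\sigma_i(y,z)\,dy^2\,dz^2}{y(1-y)\,z(1-z)\,(y-z)^2}.
\]
This is the unique symmetric kernel that is a quadratic differential in each variable, has at most simple poles at the marked points, and otherwise has only a double pole on the diagonal, with leading coefficient $\phi_v^u$. So it does not depend on $i$. For internal $i,j$ at $v$, put $w=w_i(y)$, $w'=w_j(z)$ and expand
\begin{equation}\label{eq:neumann}
K_v=\Big(\delta_{ij}\frac{u_i\,ww'}{(w-w')^2}+\sum_{n,m\ge1}K^{ij}_{nm}w^nw'^m\Big)\Big(\frac{dw}{w}\Big)^2\Big(\frac{dw'}{w'}\Big)^2 .
\end{equation}
For $i=j$ the first term removes the double pole, and symmetry excludes a simple pole. Put $K^{ij}_{nm}=0$ if $i$ and $j$ lie at different vertices. We define symmetric matrices indexed by $\sI\times\Z_{>0}$, and a power series in $q$, by
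\begin{gather*}
K=\big(K^{ij}_{nm}\big),\qquad \Pi=\Big(\delta_{\bi j}\,\delta_{nm}\frac{q_i^n}{n\,u_i}\Big),\\
D_u(q)=\det(1-\Pi K)^{-1/2}:=\exp\sum_{k\ge1}\frac{\Tr(\Pi K)^k}{2k}.
\end{gather*}
The series $D_u$ depends on neither $c$ nor $h$.

\subsection{The recursion}
Let $e=\{i,\bi\}$ be an edge and $\one_e\in\C^{\sE\sqcup\sL}$ the corresponding unit vector. The projection along $u$ to the hyperplane $h_e=h_{r,s}$ is
\[
\pi^e_{r,s}(h)=h+\frac{h_{r,s}-h_e}{u_e}\,u .
\]
On this hyperplane define the polynomial
\[
R^e_{r,s}(h)=A_{r,s}\,f_{r,s}(h_{i'},h_{i''})\,f_{r,s}(h^+_{\bi'},h^+_{\bi''}),\qquad h^+_j=h_j+rs\,\delta_{ij}.
\]
The shift in $h^+$ matters only if $e$ is a loop. Put $H=F_u/D_u$.

\begin{theorem}[Elliptic recursion]\label{thm:main}
Let $b^2\notin\mathbb Q$. For every channel and every direction $u$,
\[
H(h;q)=1+\sum_{e\in\sE}\ \sum_{r,s\ge1}\frac{q_e^{rs}\,R^e_{r,s}\big(\pi^e_{r,s}(h)\big)}{h_e-h_{r,s}}\;H\big(\pi^e_{r,s}(h)+rs\,\one_e;\,q\big).
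\]
\end{theorem}

Every term of the sum has positive degree in $q$, so the recursion determines $H$. We solve it in Corollary \ref{cor:closed}. If $u$ vanishes on the legs, the external weights are never shifted.

\subsection{Strategy of proof}
We restrict a coefficient of $F_u$ to the line $h+tu$ and decompose it, as a rational function of $t$, into its polar part and its regular part.

\subsubsection{Polar part}
The following is known in the plumbing frame; see \cite{CCY}. We include a proof for arbitrary frames.

\begin{theorem}[Polar part]\label{thm:polar}
Let $b^2\notin\mathbb Q$. In any frame, the coefficients of $F^w$ have poles only along the hyperplanes $h_e=h_{r,s}$. These poles are at most simple, and
\[
\Res_{h_e=h_{r,s}}F^w(h;q)=q_e^{rs}\,R^e_{r,s}(h)\,F^w(h+rs\,\one_e;q).
\]
\end{theorem}

\subsubsection{Regular part}
In a general frame, the coefficients of the block grow like higher and higher powers of $t$. The growth comes from the terms with $m=0$ in \eqref{eq:ward}. In the flat frame the leading parts of these terms are the residues of a rational differential, so they cancel. The Virasoro algebra then contracts to a Heisenberg algebra, and each $\rho_v$ becomes a Gaussian functional.

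For $\beta\in\C^{\sE\sqcup\sL}$, define the vector $\mu=(\mu_{i,n})$ by the expansions in the flat frame
\[
\phi_v^\beta=\Big(\beta_i+\sum_{n\ge1}\mu_{i,n}w_i^n\Big)\Big(\frac{dw_i}{w_i}\Big)^2,\qquad i\in\sI.
\]

\begin{theorem}[Large weight limit]\label{thm:limit}
For all $c\in\C$ and $a,\beta\in\C^{\sE\sqcup\sL}$, coefficientwise in $q$,
\[
\lim_{T\to\infty}F_u(a+T\beta+T^2u;q)=D_u(q)\exp\Big(\tfrac14\,\mu^{\top}(1-\Pi K)^{-1}\Pi\,\mu\Big).
\]
In particular, $F_u(h+tu;q)\to D_u(q)$ as $t\to\infty$.
\end{theorem}

\subsection{Other frames}
Blocks in different frames differ by a change of variables and by a factor whose logarithm is linear in $c$ and $h$. This kind of covariance is standard (compare \cite{Hu}). We prove it in the following form, and the proof computes all the functions that appear.

\begin{theorem}[Change of frame]\label{thm:frame}
Let $w,\tilde w$ be frames. There are holomorphic germs $q_e(x)=x_e(1+O(x))$, $\lambda_l(x)=1+O(x)$ and $\Phi(x)=O(x)$ at $0\in\C^\sE$, independent of $c$ and $h$, such that
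\[
F^w(h;x)=e^{c\Phi}\prod_{e\in\sE}\Big(\frac{q_e}{x_e}\Big)^{h_e}\prod_{l\in\sL}\lambda_l^{h_l}\cdot F^{\tilde w}(h;q(x)).
\]
For small $x\in(\C^*)^\sE$ there is an isomorphism of pointed curves $C^w(x)\to C^{\tilde w}(q(x))$ whose derivative at $o_l$, in the coordinate $z_l$, is $\lambda_l$.
\end{theorem}

Thus the usual block in every channel has the form found by Zamolodchikov for four points:
\begin{equation}\label{eq:plumbing}
F^{\rm pl}(h;x)=e^{c\Phi}\prod_{e}\Big(\frac{q_e}{x_e}\Big)^{h_e}\prod_{l}\lambda_l^{h_l}\cdot D_u(q)\,H(h;q).
\end{equation}

\subsection{The comb channel}
Let $k\ge0$. Place weights $d_1,d_2,\Delta_1,\dots,\Delta_k,d_3,d_4$ at the points $0,y_0,y_1,\dots,y_k,1,\infty$ of the sphere. The comb channel is the path with these legs in this order, and with edge weights $h_0,\dots,h_k$. For each $i\in\sI$, take $i'$ to be the leg at its vertex that is not placed at $0$ or $\infty$. With $y_{k+1}=1$ and $x_j=y_j/y_{j+1}$, the usual block is
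\[
\mathcal F=y_0^{\,h_0-d_1-d_2}\prod_{j=1}^k y_j^{\,h_j-h_{j-1}-\Delta_j}\cdot F^{\rm pl}(h;x).
\]
Take $u$ equal to $1$ on edges and $0$ on legs. In terms of the nomes $q_0,\dots,q_k$, put
\begin{gather*}
\sq=\frac{q_0\cdots q_k}{16},\qquad \zeta_j=\frac{q_j\cdots q_k}{4}\quad(1\le j\le k),\\
E=\prod_{m\ge1}(1-\sq^{2m}),\qquad
\Theta(\zeta)=\prod_{m\ge0}(1-\sq^{2m}\zeta)(1-\sq^{2m+2}\zeta^{-1}).
\end{gather*}
Let $\theta_a(\nu)$ be the Jacobi theta functions with nome $\sq$, let $\theta_a=\theta_a(0)$, and put
\[
X(\zeta)=\frac{\theta_2^2\,\theta_3(\nu)^2}{\theta_3^2\,\theta_2(\nu)^2},\qquad \zeta=e^{2\sqrt{-1}\,\nu}.
\]

\begin{theorem}[Comb channel]\label{thm:comb}
The nomes are determined by $y_0=\theta_2^4/\theta_3^4$ and $y_j=X(\zeta_j)$ for $1\le j\le k$, and
\begin{equation}\label{eq:comb}
\mathcal F=\frac{E^{(c-1)/2}\ \prod_{j=0}^kq_j^{h_j}\cdot H(h;q)}
{y_0^{d_1+d_2}(1-y_0)^{d_2+d_3}\,\theta_3^{4(d_1+\dots+d_4)}\prod_{j=1}^k\big(\theta_3^4\,y_j(y_j-y_0)(1-y_j)\big)^{\Delta_j/2}}.
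\end{equation}
If $h_j=Q^2/4+(T+\beta_j/2)^2$ and $\delta_j=(\beta_{j-1}-\beta_j)/2$, then
\begin{equation}\label{eq:AK}
\lim_{T\to\infty}H=\prod_{j=1}^k\Big(\frac{E^2}{\Theta(\zeta_j^2)}\Big)^{\delta_j^2}
\prod_{1\le j<l\le k}\Big(\frac{\Theta(\zeta_j/\zeta_l)}{\Theta(\zeta_j\zeta_l)}\Big)^{2\delta_j\delta_l}.
\end{equation}
\end{theorem}

Formula \eqref{eq:comb} is an identity of power series after division by the leading monomial. Since $y_0(1-y_0)\theta_3^{12}=16\sq E^{12}$, the case $k=0$ is the formula of \cite{Z2}. For $k=1$ and $e^{2\sqrt{-1}\,\nu}=q_0/4$ we have $q_0E^2/\Theta(\zeta_1^2)=2\sqrt{-1}\,\theta_1'(0)/\theta_1(2\nu)$. So \eqref{eq:comb} and \eqref{eq:AK} prove the five-point asymptotic formula of \cite[Section 2]{AK}.

\begin{remark}
Several of the ideas used here have earlier sources. Moving many weights along a line, and the simplification of the Gram matrix at large weight, appear in \cite[Section 3]{CCY}. The nome was interpreted as a sewing parameter on a flat pillow in \cite{MSZ}, and \cite[Section 4.3.4]{R} suggests deriving the four-point asymptotics there. Flat local coordinates and coefficients like $K^{ij}_{nm}$ are standard in string field theory \cite{LPP}, where F\i rat \cite{Fi} related Strebel differentials to the WKB limit of classical blocks. Determinants like $D_u$ arise in sewing free bosons \cite{MT}.
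\end{remark}

\begin{remark}
Our identities for blocks hold coefficientwise, and we do not study the convergence of $H$. The convergence of $D_u$ is treated in Proposition \ref{prop:domain}. For rational $b^2$, the coefficients of $H$ are obtained from Theorem \ref{thm:main} as limits in $b$, although single terms of the recursion may be singular.
\end{remark}

\part{The polar part}

\section{Singular vectors}

\subsection{Three-point functionals}

\begin{lemma}\label{lem:variation}
Let $w^\tau$ be a smooth family of frames, and write $\partial_\tau w_i^\tau=\eta_i(w_i^\tau)$ with $\eta_i(w)=\sum_{n\ge1}\eta_{i,n}w^{n+1}$. Then
\[
\partial_\tau\rho_v=-\rho_v\circ L(\eta),\qquad L(\eta)=\sum_{i,n}\eta_{i,n}L_n^{(i)}.
\]
\end{lemma}

\begin{proof}
Fix $\xi$ and write $\xi=g_i(w_i^\tau)\partial_{w_i^\tau}$. Then
\[
\partial_\tau g_i=\eta_i'g_i-\eta_ig_i',\qquad
\partial_\tau\{w_i^\tau,z_i\}\,dz_i^2=\eta_i'''\,(dw_i^\tau)^2 .
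\]
By the commutation relations, these two formulas say that $\partial_\tau T(\xi)=[L(\eta),T(\xi)]$. Differentiating $\rho_v\circ T(\xi)=0$ shows that $\partial_\tau\rho_v+\rho_v\circ L(\eta)$ satisfies the Ward identities. It vanishes on $\bigotimes|h_i\rangle$, so it is zero.
\end{proof}

\begin{lemma}\label{lem:factor}
In any frame, if the half-edge $i$ has weight $h_{r,s}$, then $\rho_v\circ\iota^{(i)}$ is $f_{r,s}(h_{i'},h_{i''})$ times the functional with weight $h_{r,s}+rs$ at $i$.
\end{lemma}

\begin{proof}
The functional $\rho_v\circ\iota^{(i)}$ satisfies the Ward identities, so we only need its value on the highest weight vector. The operator $L(\eta)$ kills a tensor product of singular and highest weight vectors. By Lemma \ref{lem:variation}, the value is therefore independent of the frame, and it is given by \eqref{eq:fusion}.
\end{proof}

\subsection{The inverse Shapovalov form}
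We identify every $M(h)$ with $U_-$.

\begin{lemma}\label{lem:omega}
Let $b^2\notin\mathbb Q$. At $h=h_{r,s}$, the tensor $\Omega_N(h)$ has at most a simple pole, with residue
$A_{r,s}(\iota\otimes\iota)\Omega_{N-rs}(h_{r,s}+rs)$.
The Shapovalov form is nondegenerate on $M(h_{r,s})/\operatorname{Im}\iota$.
\end{lemma}

\begin{proof}
Put $\delta=h-h_{r,s}$ and $\chi=\chi_{r,s}|h\rangle$. The level $N$ part of $U_-\chi$ has dimension $p(N-rs)$, and at $\delta=0$ it lies in the radical. After choosing a complement, the Gram matrix therefore has the form
\[
\begin{pmatrix}\delta G_1&\delta G_2\\ \delta G_2^\top&G_3\end{pmatrix}
\]
with $G_1,G_2,G_3$ polynomial in $\delta$. By \eqref{eq:kac}, its determinant vanishes to order exactly $p(N-rs)$. Hence $G_1(0)$ and $G_3(0)$ are invertible. This proves the last assertion. It also shows that the inverse matrix has at most a simple pole, whose residue is $G_1(0)^{-1}$ in the upper left block and zero elsewhere.

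Let $x,y\in U_-$ have level $N-rs$, and let $\dagger$ denote the adjoint. By the PBW theorem, $x^\dagger y$ is the sum of a polynomial $S_{x,y}(L_0)$ and of terms $n_-g(L_0)n_+$, where $n_+$ and $n_-^\dagger$ are nonconstant monomials in the $L_n$, $n\geq1$. Both $n_+\chi$ and $n_-^\dagger\chi$ are $O(\delta)$. By \eqref{eq:norm},
\[
\langle x\chi,y\chi\rangle=\delta\,A_{r,s}^{-1}S_{x,y}(h_{r,s}+rs)+O(\delta^2).
\]
So $A_{r,s}G_1(0)$ is the Gram matrix of $M(h_{r,s}+rs)_{N-rs}$.
\end{proof}

\section{Proof of Theorem \ref{thm:polar}}
The functionals $\rho_v$ are polynomial in $h$, so the poles of \eqref{eq:block} are those of the $\Omega_{N_e}(h_e)$. They are located by \eqref{eq:kac} and described by Lemma \ref{lem:omega}. Taking the residue at $h_e=h_{r,s}$ replaces $\sum_Nq_e^N\Omega_N(h_e)$ by
\[
A_{r,s}\,q_e^{rs}\,(\iota\otimes\iota)\sum_Nq_e^N\,\Omega_N(h_{r,s}+rs).
\]
Apply Lemma \ref{lem:factor} first at $i$ and then at $\bi$. In the second application the weight at $i$ has already been raised by $rs$, which accounts for $h^+$. \qed

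\part{The regular part}
In this part we work in the flat frame of a direction $u$.

\section{Ward identities in the flat frame}

\begin{lemma}\label{lem:residues}
Let $i\in\sI$ lie at $v$, and let $n\ge1$. Then
\begin{equation}\label{eq:zero-modes}
\sum_{j\text{ at }v}C^{ij}_{n0}\,u_j=0,\qquad \sum_{j\text{ at }v}C^{ij}_{n0}\,\beta_j=-\mu_{i,n}.
\end{equation}
For internal $j$ at $v$ and $m\ge1$,
\begin{equation}\label{eq:CK}
K^{ij}_{nm}=-m\,u_j\,C^{ij}_{nm}.
\end{equation}
\end{lemma}

\begin{proof}
The rational $1$-form $\xi^{i,n}\phi_v^\beta$ has poles only at the marked points, and its residue at $o_j$ is $\delta_{ij}\mu_{i,n}+C^{ij}_{n0}\beta_j$. This proves the second identity in \eqref{eq:zero-modes}. The first is the case $\beta=u$, in which $\mu=0$ by the definition of the flat frame.

Now fix $z\ne o_j$ near $o_j$, put $w'=w_j(z)$, and consider the $1$-form in $y$
\[
\xi^{i,n}(y)\,K_v(y,z)\,(dw'/w')^{-2}.
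\]
It is regular at the marked points other than $o_i$, because $\xi^{i,n}$ vanishes there and $K_v$ has at most a simple pole. By \eqref{eq:neumann}, its residue at $o_i$ is
\[
\delta_{ij}\,n\,u_i\,w'^{-n}+\sum_{m\ge1}K^{ij}_{nm}w'^m .
\]
Write $\xi^{i,n}=g(w_j)w_j\partial_{w_j}$. The residue at the remaining pole $y=z$ is
\[
u_j\,w'g'(w')=-\delta_{ij}\,n\,u_j\,w'^{-n}+\sum_{m\ge1}m\,u_j\,C^{ij}_{nm}w'^m .
\]
The two residues add up to zero, which is \eqref{eq:CK}.
\end{proof}

\section{Proof of Theorem \ref{thm:limit}}
Put $\eps=1/T$ and $h=a+\eps^{-1}\beta+\eps^{-2}u$, and work over $\C(\!(\eps)\!)$. Each coefficient of $F_u$ is rational in $\eps$. We show that it lies in $\C[\![\eps]\!]$ and compute it modulo $\eps$.

\medskip
\noindent{\bf Step 1:} {\it contract the Virasoro algebra.}

On $M(h_i)$ put $J_n=\eps L_n-\delta_{n,0}\,\eps^{-1}u_i$. Then
\[
[J_m,J_n]=\eps(m-n)J_{m+n}+\Big(2mu_i+\frac{\eps^2c}{12}(m^3-m)\Big)\delta_{m+n,0},
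\]
and $J_0|h_i\rangle=(\beta_i+\eps a_i)|h_i\rangle$. For $i\in\sI$, let $\Lambda_i$ be the $\C[\![\eps]\!]$-span of the PBW basis $J_{-n_1}\cdots J_{-n_k}|h_i\rangle$, $n_1\ge\dots\ge n_k\geq1$. By these relations $\Lambda_i$ is stable under all $J_n$. Moreover $\Lambda_i/\eps\Lambda_i=\C[p_{i,1},p_{i,2},\dots]$, with
\[
J_{-n}=p_{i,n},\qquad J_0=\beta_i,\qquad J_n=2n\,u_i\,\partial_{i,n}\qquad(n\ge1),
\]
where $\partial_{i,n}=\partial/\partial p_{i,n}$. For a leg $l$, put $\Lambda_l=\C[\![\eps]\!]\,|h_l\rangle$. It is stable under the $J_n$ with $n\geq0$.

\medskip
\noindent{\bf Step 2:} {\it specialize the edges.}

The Shapovalov form on $\Lambda_i$ takes values in $\C[\![\eps]\!]$. Modulo $\eps$ it makes $p_{i,n}$ adjoint to $2nu_i\partial_{i,n}$. So the monomials $\prod_np_{i,n}^{k_n}$ are orthogonal, with norms $\prod_nk_n!\,(2nu_i)^{k_n}$. These norms are nonzero because $u_i\ne0$. Hence $\Omega_N(h_e)\in\Lambda_i\otimes\Lambda_\bi$, and modulo $\eps$,
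\begin{equation}\label{eq:edges}
\bigotimes_e\sum_Nq_e^N\Omega_N(h_e)\equiv
\exp\Big(\sum_{e=\{i,\bi\}}\sum_{n\ge1}\frac{q_e^n\,p_{i,n}\,p_{\bi,n}}{2n\,u_e}\Big)=\exp\big(\tfrac14\,p^\top\Pi\,p\big).
\end{equation}

\medskip
\noindent{\bf Step 3:} {\it specialize the vertices.}

For $i\in\sI$, multiply \eqref{eq:ward} by $\eps$:
\[
\rho_v(J^{(i)}_{-n}\psi)=-\sum_j\sum_{m\ge0}C^{ij}_{nm}\,\rho_v(J^{(j)}_m\psi)
-\Big(\eps^{-1}\sum_jC^{ij}_{n0}u_j+\eps\,c\,\kappa(\xi^{i,n})\Big)\rho_v(\psi).
\]
The coefficient of $\eps^{-1}$ vanishes by \eqref{eq:zero-modes}. By induction on the level, $\rho_v$ therefore maps $\bigotimes_j\Lambda_j$ to $\C[\![\eps]\!]$. Let $\bar\rho$ be the reduction of $\bigotimes_v\rho_v$ modulo $\eps$. By Lemma \ref{lem:residues}, for every polynomial $f(p)$,
\[
\bar\rho(p_{i,n}f)=\mu_{i,n}\,\bar\rho(f)+2\sum_{j,m}K^{ij}_{nm}\,\bar\rho(\partial_{j,m}f).
\]
Together with $\bar\rho(1)=1$, this gives
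\begin{equation}\label{eq:gauss}
\bar\rho(f)=\exp\big(\mu^\top\partial+\partial^\top K\partial\big)f\,\big|_{p=0}.
\end{equation}
That is, $\bar\rho$ is the Gaussian expectation with mean $\mu$ and covariance $2K$.

\medskip
\noindent{\bf Step 4:} {\it evaluate.}

By \eqref{eq:edges} and \eqref{eq:gauss}, the limit exists and equals
\[
\bar\rho\Big(\exp\big(\tfrac14p^\top\Pi p\big)\Big)=\det(1-\Pi K)^{-1/2}\exp\Big(\tfrac14\mu^\top(1-\Pi K)^{-1}\Pi\mu\Big).
\]
To justify this identity, note that only finitely many variables occur up to any given order in $q$. In each degree in $\Pi$, both sides are polynomials in the entries of $\Pi$, $K$ and $\mu$. For real data with $K$ positive definite and $\Pi$ small, the identity is the usual Gaussian integral. \qed

\section{Proof of Theorem \ref{thm:main}}
Let $h$ be generic, and consider a coefficient of $F_u(h+tu;q)$ as a rational function of $t$. The points
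\[
t^e_{r,s}=(h_{r,s}-h_e)/u_e
\]
are distinct. By Theorem \ref{thm:polar}, the function has at most simple poles at these points and no other poles. Its residue in $t$ is $u_e^{-1}$ times the residue in $h_e$, taken at $\pi^e_{r,s}(h)$. By Theorem \ref{thm:limit} with $\beta=0$, its value at $t=\infty$ is the corresponding coefficient of $D_u$. Hence
\[
F_u(h+tu;q)=D_u(q)+\sum_{e,r,s}\frac{q_e^{rs}R^e_{r,s}(\pi^e_{r,s}(h))}{u_e\,(t-t^e_{r,s})}\,F_u\big(\pi^e_{r,s}(h)+rs\,\one_e;q\big).
\]
Set $t=0$ and divide by $D_u$. \qed

\medskip
Iteration gives a closed formula. For four points, compare \cite{Pe}.

\begin{corollary}\label{cor:closed}
Let $b^2\notin\mathbb Q$. For a sequence $(e_k,r_k,s_k)_{1\le k\le\ell}$ of edges and positive integers, put $m_k=\sum_{j\le k}r_js_j\one_{e_j}$ and $t_0=0$. Define $t_k$ by $(h+m_{k-1}+t_ku)_{e_k}=h_{r_k,s_k}$. Then
\[
F_u(h;q)=D_u(q)\sum_{\ell\ge0}\ \sum_{(e_k,r_k,s_k)}\ \prod_{k=1}^\ell
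\frac{q_{e_k}^{r_ks_k}\,R^{e_k}_{r_k,s_k}(h+m_{k-1}+t_ku)}{u_{e_k}\,(t_{k-1}-t_k)} .
\]
\end{corollary}

\begin{proof}
After $k$ steps of the recursion, the argument of $H$ is $h+m_k+t_ku$. No denominator vanishes identically. Indeed, if $e_k=e_{k-1}$ it equals $h_{r_{k-1},-s_{k-1}}-h_{r_k,s_k}\ne0$, and otherwise it is a nonconstant function of $h$.
\end{proof}

\section{The determinant}

\subsection{Examples}

\begin{example}[Necklace]\label{ex:tube}
Suppose $u_i=u_{i''}=1$ and $u_{i'}=0$. Then $w_i=z_i$ and $\xi^{i,n}=(z_i^{-n}-1)z_i\partial_{z_i}$. If $j=i''$ is internal and $z_j=1/z_i$, then \eqref{eq:CK} gives
\[
K^{ii}_{nm}=0,\qquad K^{ij}_{nm}=n\,\delta_{nm}.
\]
For a necklace of such vertices, $D_u=\prod_{n\geq1}\big(1-\prod_eq_e^n\big)^{-1}$. For the comb, with $u=1$ on the edges and on the legs at $0$ and $\infty$, and $u=0$ on the other legs, $D_u=1$. In these two cases Theorem \ref{thm:main} gives the recursions of \cite[Section 3]{CCY}.
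\end{example}

\begin{example}[Genus two]
Take two vertices joined by three edges, with the same orderings at both vertices, and let $u=(1,1,1)$. Then $w_i=z_i+\frac12z_i^2+\frac9{16}z_i^3+\cdots$. We find $K^{ii}_{11}=-\frac{11}{16}$, and $K^{ij}_{11}=\pm\frac12$ for distinct $i,j$ at one vertex. Hence
\[
D_u=1+\tfrac14(q_1q_2+q_1q_3+q_2q_3)+\tfrac{121}{512}(q_1^2+q_2^2+q_3^2)+\cdots .
\]
As a check, at $x_2=x_3=0$ and $h=tu$ the block $F^{\rm pl}$ is the four-point block with all five weights equal to $t$. The Gram matrices of levels $1$ and $2$ show that the coefficient of $x_1^2$ in its logarithm is $\frac{37}{64}t+\frac{121-25c}{512}+O(t^{-1})$. The term $\frac{121}{512}$ is the one predicted by \eqref{eq:plumbing}.
\end{example}

\subsection{Convergence}

\begin{proposition}\label{prop:domain}
Suppose that the maps $w_i^{-1}$, $i\in\sI$, extend to embeddings of discs $|w|<\sr_i$ with disjoint images. Then $D_u$ is holomorphic and nowhere zero on the polydisc $|q_i|<\sr_i\sr_\bi$.
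\end{proposition}

If all entries of $u$ are nonnegative, one may take the discs of the Strebel differentials $-\phi^u_v$ \cite[\S23]{S}. For four points, with $u=0$ on the legs, this gives the disc $|\sq|<1$.

\begin{proof}
We follow the proof of the Grunsky inequalities. Choose a square root of each $u_e$, and put $k^{ij}_{nm}=K^{ij}_{nm}/(\sqrt{nm}\sqrt{u_i}\sqrt{u_j})$. The double cover of $S_v$ on which $\sqrt{\phi_v^u}$ is defined has at most two branch points, so it consists of one or two spheres. On it, the bidifferential
\[
\frac{K_v(y,z)}{\sqrt{\phi^u_v(y)\phi^u_v(z)}}=\frac{\sigma_i(y,z)\,dy\,dz}{(y-z)^2\sqrt{\sigma_i(y,y)\sigma_i(z,z)}}
\]
has poles only over the diagonal. Indeed, $dz/\sqrt{\sigma_i(z,z)}$ is holomorphic over a simple zero of $\sigma_i(z,z)$, and if there is a double zero then $\sigma_i(y,z)^2=\sigma_i(y,y)\sigma_i(z,z)$.

Each of the discs has two disjoint lifts. Let $(a_{i,n})$ be a finitely supported sequence. A linear combination of Taylor coefficients in $y$ of the bidifferential is a differential without residues. By \eqref{eq:neumann}, we can choose it so that its primitive $g$ has poles only at the centers of the lifted discs, with expansions
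\[
g=\text{const}\pm\sum_{m\ge1}\frac{a'_{j,m}w_j^m-a_{j,m}w_j^{-m}}{\sqrt m},\qquad a'_{j,m}=\sum_{i,n}a_{i,n}k^{ij}_{nm}.
\]
Let $\sr'_j<\sr_j$. By Stokes' theorem, the Dirichlet integral of $g$ outside the lifts of the discs $|w_j|<\sr_j'$ is a positive multiple of
\[
\sum_{j,m}\big(|a_{j,m}|^2\,\sr_j'^{\,-2m}-|a'_{j,m}|^2\,\sr_j'^{\,2m}\big).
\]
This sum is therefore nonnegative. Letting $\sr'_j\to\sr_j$, we see that the matrix $(\sr_i^nk^{ij}_{nm}\sr_j^m)$ has norm at most $1$ on $\ell^2$.

Conjugation by $\operatorname{diag}\big(\sr_i^n/(\sqrt{n}\sqrt{u_i})\big)$ turns $\Pi K$ into the matrix with entries
$(q_i/\sr_i\sr_\bi)^n\cdot\sr_\bi^{\,n}k^{\bi j}_{nm}\sr_j^m$.
On the polydisc this matrix is trace class of norm less than $1$, locally uniformly in $q$. So the series defining $\log D_u$ converges there.
\end{proof}

\part{Change of frame}

\section{Proof of Theorem \ref{thm:frame}}
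Put $w^\tau=(1-\tau)w+\tau\tilde w$ for $0\le\tau\le1$. Let $F^\tau$ be the block in this frame, and let $\eta_{i,n}$ be as in Lemma \ref{lem:variation}. We set $\eta_{i,n}=0$ if $n\le0$ or if $i$ is a leg.

\medskip
\noindent{\bf Step 1:} {\it construct vector fields on the pairs of pants.}

Choose $\sr>0$ so that, for all $\tau$, the inverses of the $w_i^\tau$ embed the closed disc of radius $2\sr$ with disjoint images. In the coordinate $z=z_i$,
\[
\xi^{i,n}=\Big(\Res_{y=0}\ \frac{z(1-z)}{y(1-y)(z-y)}\,\frac{w_i^\tau(y)^{1-n}}{(w_i^{\tau})'(y)}\,dy\Big)\partial_z .
\]
Indeed, the right side vanishes at $1$ and $\infty$, and moving the contour across $y=z$ gives the required polar part. Cauchy estimates on the contour $|w_i^\tau|=2\sr$ give a constant $M$, independent of $\tau$, with
\[
|C^{ij}_{nm}|\le M\sr^{-n-m},\qquad |\kappa(\xi^{i,n})|\le M\sr^{-n},\qquad|\eta_{i,n}|\le M\sr^{-n}.
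\]
Consider the linear system
\begin{equation}\label{eq:system}
\gamma_{i,-n}=-q_i^n\,\gamma_{\bi,n}\quad(i\in\sI,\ n\ge1),\qquad
\gamma_{j,m}=\eta_{j,m}+\sum_{i,n}\gamma_{i,-n}C^{ij}_{nm}\quad(m\ge0).
\end{equation}
Here $j$ is any half-edge, and the sum is over internal $i$ at the vertex of $j$. Substitute the second equation in the first. For small $q$ this gives a contraction in the norm $\sum_{i,n}|\gamma_{i,-n}|\sr^{-n}$, with constant at most $M\sum_{i,n}(|q_i|/\sr^2)^n$. So there is a solution, holomorphic in $q$ near $0$, with $\gamma_{i,-n}=O\big((|q_i|/\sr)^n\big)$.

The vector field $\xi_v=\sum_{i,n}\gamma_{i,-n}\xi^{i,n}$ therefore converges outside the discs $|w_i^\tau|\le|q_i|/\sr$, and it vanishes at the legs. For edges $e=\{i,\bi\}$ and legs $l$, put
\[
\alpha_e=\gamma_{i,0}+\gamma_{\bi,0},\qquad\alpha_l=\gamma_{l,0},\qquad \kappa=\sum_{i,n}\gamma_{i,-n}\,\kappa(\xi^{i,n}).
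\]
These functions of $(\tau,q)$ vanish at $q=0$ and do not depend on $c$ or $h$.

\medskip
\noindent{\bf Step 2:} {\it derive a differential equation for the block.}

Let $Y_{j,m}$ be the series obtained from \eqref{eq:block} by applying $L_m$ to the tensor factor $j$. For a leg, $Y_{l,0}=h_lF^\tau$ and $Y_{l,m}=0$ for $m\ge1$. For $i\in\sI$ and $n\ge1$, the grading and \eqref{eq:adjoint} give
\begin{equation}\label{eq:Y}
Y_{i,0}=(h_i+q_i\partial_{q_i})F^\tau,\qquad Y_{\bi,n}=q_i^n\,Y_{i,-n}.
\end{equation}
Multiply \eqref{eq:ward} by $\gamma_{i,-n}$ and sum over $i\in\sI$ and $n\geq1$. We get the $q$-adically convergent identity
\[
\sum_{i,\,n\ge1}\gamma_{i,-n}Y_{i,-n}+\sum_{j,\,m\ge0}(\gamma_{j,m}-\eta_{j,m})Y_{j,m}+c\,\kappa F^\tau=0 .
\]
By \eqref{eq:system} and \eqref{eq:Y}, the terms $\gamma_{i,-n}Y_{i,-n}$ and $\gamma_{\bi,n}Y_{\bi,n}$ cancel. By Lemma \ref{lem:variation}, $-\sum\eta_{j,m}Y_{j,m}=\partial_\tau F^\tau$. Hence
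\[
\Big(\partial_\tau+\sum_e\alpha_e(q_e\partial_{q_e}+h_e)+\sum_l\alpha_lh_l+c\,\kappa\Big)F^\tau=0 .
\]
Solve $dq_e/d\tau=\alpha_eq_e$ with $q(0)=x$. For small $x$, the solution exists on $[0,1]$ and is holomorphic in $x$. Integrating along it gives the formula of the theorem, with
\[
\frac{q_e}{x_e}=\exp\int_0^1\alpha_e\,d\tau,\qquad\lambda_l=\exp\int_0^1\alpha_l\,d\tau,\qquad\Phi=\int_0^1\kappa\,d\tau .
\]

\medskip
\noindent{\bf Step 3:} {\it identify the curves.}

Consider the family of curves $C^{w^\tau}(q(\tau))$ over $[0,1]$, with the vector field $\partial_\tau+\xi_v$ on the piece that comes from $S_v$. In the chart $(\tau,w_i)$, where $w_i=w_i^\tau$, this vector field is
\[
\partial_\tau+\sum_{n\in\Z}\gamma_{i,n}w_i^{n+1}\partial_{w_i}.
\]
By \eqref{eq:system} and the definition of $\alpha_e$, the expressions for $i$ and $\bi$ agree under $w_iw_\bi=q_e(\tau)$. So the pieces patch to a lift of $\partial_\tau$ that is holomorphic along the fibers and tangent to the marked sections. Its flow is the required isomorphism. The linear part of $\xi_v$ at $o_l$ is $\alpha_l$, so the derivative of the flow there is $\lambda_l$. \qed

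\section{Proof of Theorem \ref{thm:comb}}

\subsection{The determinant}
The $k$ middle vertices are as in Example \ref{ex:tube}. At each of the two end vertices, $\phi_v^u=dz^2/(z^2(1-z))$ in the coordinate $z=z_i$. The flat coordinate $w=w_i$ is given by
\[
z=\frac{4\omega}{(1+\omega)^2},\qquad\omega=\frac w4 .
\]
Thus $S_v$ is the quotient of the $\omega$-sphere by $\omega\mapsto1/\omega$, and the legs lie at $\omega=\pm1$. The vector field $(\omega^{-n}-\omega^n)\omega\partial_\omega$ is invariant and vanishes at $\pm1$. Hence
\begin{equation}\label{eq:cap}
\xi^{i,n}=(w^{-n}-16^{-n}w^n)\,w\partial_w,\qquad K^{ii}_{nm}=16^{-n}n\,\delta_{nm}.
\end{equation}
It follows that $\Pi K$ preserves the index $n$. For each $n$ it is a weighted cyclic permutation of the $2k+2$ internal half-edges, and the product of the weights is $\sq^{2n}$. Therefore $D_u=E^{-1/2}$.

\subsection{The sewn curve}
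Let $\zeta$ be the coordinate $\omega$ of the end vertex with weights $d_3,d_4$. The sewing relations continue it along the comb. On the $j$-th middle sphere, $\zeta/\zeta_j$ is the coordinate $z_i$ of the half-edge with weight $h_{j-1}$. At the other end vertex, $\omega=\sq/\zeta$. So the curve sewn in the flat frame is
\[
\C^*/(\zeta\sim\zeta^{-1}\sim\sq^2\zeta),
\]
with legs at $-\sq,\sq,\zeta_1,\dots,\zeta_k,1,-1$. The function $X$ is the square of the Jacobi function $\operatorname{dc}$. It maps this curve isomorphically to the sphere, and sends $-\sq,\sq,1,-1$ to $0,\theta_2^4/\theta_3^4,1,\infty$.

An isomorphism between spheres with at least three marked points is unique. So Theorem \ref{thm:frame} gives $y_0=\theta_2^4/\theta_3^4$ and $y_j=X(\zeta_j)$. The differential equation of $\operatorname{dc}$ reads
\[
\Big(\frac{d\zeta}{\zeta}\Big)^2=\frac{dX^2}{\theta_3^4\,X(X-y_0)(1-X)}.
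\]
On each piece of the flat curve, the left side is $\phi_v^u$. On the pieces of the plumbing curve, the corresponding coordinates $z_i$ are $y_0/X$, $X/y_j$ and $X$. Comparing leading coefficients at the legs gives
\[
\lambda=\theta_3^{-4}\ \text{ at }0,\infty,\qquad
\lambda=\frac{\theta_3^{-4}}{1-y_0}\ \text{ at }y_0,1,\qquad
\lambda=\frac{\theta_3^{-2}\,y_j}{\sqrt{y_j(y_j-y_0)(1-y_j)}}\ \text{ at }y_j .
\]

\subsection{The anomaly}
By \eqref{eq:plumbing} and the last two subsections, \eqref{eq:comb} follows from the next lemma.

\begin{lemma}
$e^{\Phi}=E^{1/2}$.
\end{lemma}

\begin{proof}
Since $\Phi$ is independent of $c$, we may take $b^2\notin\mathbb Q$; then $c\neq0$. Set all weights to $0=h_{1,1}$, and let $V=M(0)/\iota M(1)$ be the vacuum module. By Lemma \ref{lem:factor} and $f_{1,1}(0,0)=0$, each $\rho_v$ descends to $V^{\otimes3}$. By Lemma \ref{lem:omega}, the form on $V$ is nondegenerate. So \eqref{eq:block}, with $V$ in place of the Verma modules, defines series $Z^{\rm pl}$ and $Z$ in the plumbing and flat frames. The proof of Theorem \ref{thm:frame} applies without change and gives $Z^{\rm pl}=e^{c\Phi}Z$.

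The vacuum vector is killed by all $L_n$ with $n\ge-1$. So a vector field that is regular at a leg contributes nothing there. At a middle vertex, the fields $z^{n+1}\partial_z$, $n\in\Z$, show that $\rho_v$ is the Shapovalov form. We may therefore assume $k=0$, with $q_0=16\sq$. At an end vertex in the plumbing frame, the fields $z^{1-n}\partial_z$, $n\ge1$, show that $\rho_v$ kills all vectors of positive level. Hence $Z^{\rm pl}=1$.

Now work in the flat frame. By symmetry $Y_{i,n}=Y_{\bi,n}$, and we denote this series by $Y_n$. Since $\{w,z\}dz^2=6(1-\omega^2)^{-2}d\omega^2$, the number $\kappa_n=4^n\kappa(\xi^{i,n})$ equals $n/4$ for even $n$ and $0$ for odd $n$. The Ward identity for \eqref{eq:cap}, together with $Y_n=(16\sq)^nY_{-n}$, gives
\[
4^{-n}Y_n=-c\,\kappa_n\frac{\sq^n}{1-\sq^n}\,Z .
\]
The Ward identity for $z\partial_z=\frac{1+\omega}{1-\omega}\,w\partial_w$ is $Y_0+2\sum_{n\ge1}4^{-n}Y_n=0$. Therefore
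\[
\sq\,\partial_\sq\log Z=c\sum_{m\ge1}\frac{m\,\sq^{2m}}{1-\sq^{2m}},
\]
and so $Z=E^{-c/2}$.
\end{proof}

\subsection{The limit at fixed differences of momenta}
It remains to prove \eqref{eq:AK}. Apply Theorem \ref{thm:limit} with $\beta=\beta_j$ on the $j$-th edge and $\beta=0$ on the legs. At an end vertex, $\phi_v^\beta$ is a multiple of $\phi_v^u$, so $\mu=0$ there. At the $j$-th middle vertex, with $z=\zeta/\zeta_j$,
\[
\phi_v^\beta=\frac{\beta_{j-1}-\beta_jz}{1-z}\Big(\frac{dz}z\Big)^2 .
\]
So for all $n$, $\mu_{i,n}=2\delta_j$ on the half-edge with weight $h_{j-1}$, and $\mu_{i,n}=-2\delta_j$ on the half-edge with weight $h_j$.

Expand $\frac14\mu^\top(\Pi+\Pi K\Pi+\cdots)\mu$. Its terms are indexed by $n\ge1$ and by nonempty walks from a middle vertex $j$ to a middle vertex $l$ that turn back only at the end vertices. Give a walk the weight $W$, the product of $q_e$ for each step along an edge $e$ and of $1/16$ for each turn. The walk contributes $\delta_j\delta_lW^n/n$ if it has an odd number of turns, and $-\delta_j\delta_lW^n/n$ otherwise. After summing over $n$ and exponentiating, it contributes the factor $(1-W)^{-\delta_j\delta_l}$ or $(1-W)^{\delta_j\delta_l}$, respectively.

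The weights of the walks from $j$ to $l$ are as follows, with $m\geq0$.
\begin{enumerate}
\item For an odd number of turns: $\sq^{2m}\zeta_j\zeta_l$ and $\sq^{2m+2}/(\zeta_j\zeta_l)$.
\item For an even number of turns and $j<l$: $\sq^{2m}\zeta_j/\zeta_l$ and $\sq^{2m+2}\zeta_l/\zeta_j$.
\item For an even number of turns and $j=l$: $\sq^{2m+2}$, once in each direction.
\end{enumerate}
For $j<l$, the reversed walks from $l$ to $j$ give the same factors again. The product of all these factors is \eqref{eq:AK}. \qed

\end{document}
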